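\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sg}{\{\pm1\}}
\newcommand{\eps}{\varepsilon}
\newcommand{\err}{\mathrm{err}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{Cubature Method and Pseudorandom Generators\\ for Read-$k$ Branching Programs}
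\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In this paper we use cubature measures to derandomize branching programs that read each of their $n$ input bits up to $k$ times. We first expand the value function of the program, and bound the remainder by means of an auxiliary function-valued process whose Gram kernel reads each bit at most $k-1$ times. We then compose cubature measures over several periods. For every fixed $k$, this gives an explicit pseudorandom generator with error $\eps$ and seed length $O(\log^{k+1}n\cdot\log(nw/\eps))$ for oblivious read-$k$ programs of width $w$, whatever the reading sequence. The earlier bounds known to us are at least $\sqrt n$, already for $k=2$. For non-oblivious syntactic read-$k$ programs of polynomial size we obtain seed length $O(n^\gamma)$ for every $\gamma>0$. Finally, we approximate the acceptance probability of a given oblivious read-$k$ program in deterministic time polynomial in $nw/\eps$.
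\end{abstract}

\noindent{\bf MSC2020.} 68Q87, 68W25, 65D32, 65C10

\medskip
\noindent{\bf Keywords.} Read-$k$ branching programs, pseudorandom generator, cubature formula, Taylor expansion, bounded independence, deterministic approximate counting

\section{Introduction}

Consider a machine with states $[w]:=\{1,\dots,w\}$ which consults a string $x\in\sg^n$ at prescribed positions $j_1,\dots,j_L\in[n]$:
\begin{equation}\label{BP}
X_0=v_0,\qquad X_t=V_t(X_{t-1},x_{j_t}),\quad t=1,\dots,L,\qquad F(x):=G(X_L).
\end{equation}
Here $v_0\in[w]$, and the maps $V_t:[w]\times\sg\to[w]$ and $G:[w]\to[-1,1]$ are arbitrary. This is an \emph{oblivious branching program} of width $w$ and length $L$. It is \emph{read-$k$} if no position occurs more than $k$ times among $j_1,\dots,j_L$. With a uniformly random input $\xi$, it models a randomized computation with $\log w$ bits of memory that may return to each of its coin tosses a bounded number of times.

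We want to approximate $\E[F(\xi)]$ with little or no randomness. A map $\cG:\{0,1\}^\sigma\to\sg^n$ is a \emph{pseudorandom generator} with seed length $\sigma$ and error $\eps$ for a class $\cC$ if
\begin{equation}\label{PRG}
\Big|2^{-\sigma}\sum_{y\in\{0,1\}^\sigma}F(\cG(y))-\E[F(\xi)]\Big|\le\eps\qquad\text{for all }F\in\cC.
\end{equation}
In other words, it is a cubature rule with $2^\sigma$ equally weighted nodes. We call it \emph{explicit} if $\cG(y)$ can be computed from $y$ and the parameters in time polynomial in $n$ and $\sigma$.

For $k=1$, polylogarithmic seeds have long been available. Nisan \cite{Nisan} obtained seed length $O(\log n\log(nw/\eps))$ when the reading order is known, and Forbes-Kelley \cite{FK} obtained $O(\log^2n\log(nw/\eps))$ when it is not. Chen-Lyu-Tal-Wu \cite{CLTW} extended the latter result to non-oblivious read-once programs. We refer to Hatami-Hoza \cite{HH} for a survey.

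For $k\ge2$ much less is known, although exponential lower bounds for these programs go back to Alon-Maass \cite{AM}, Okolnishnikova \cite{Ok}, and Borodin-Razborov-Smolensky \cite{BRS}. The generator of Impagliazzo-Nisan-Wigderson \cite{INW} handles special reading sequences, such as repeated passes in one fixed order. For general sequences and polynomial width, Bogdanov-Papakonstantinou-Wan \cite{BPW} obtained seed length $(1-\Omega(1))n$. Gurjar-Volk \cite{GV} reduced this to $\widetilde O(n^{1-1/2^{k-1}})$, provided that the generator knows the reading sequence. Impagliazzo-Meka-Zuckerman \cite{IMZ} obtained $s^{1/2+o(1)}$ for arbitrary branching programs with $s$ nodes, which in our setting is $(nw)^{1/2+o(1)}$. None of these bounds is below $\sqrt n$. To our knowledge it has remained open whether a polylogarithmic seed is possible, even for two passes over the input in two arbitrary orders.

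In this paper we answer this question affirmatively for every fixed $k$. Theorem \ref{thm-main} gives an explicit generator for all oblivious read-$k$ programs of width $w$, which does not depend on the reading sequence, with
\begin{equation}\label{seed1}
\sigma\le C_k\,(\log n)^{k+1}\log\frac{nw}{\eps}.
\end{equation}
For $k=1$ this is the bound of \cite{FK}. The result covers formulas of arbitrary depth, over all binary gates, in which each variable occurs at most $k$ times. For such formulas \cite{IMZ} gives $n^{1/2+o(1)}$, and $n^{1/3+o(1)}$ over the De Morgan basis.

Our approach resembles, and borrows its terminology from, the cubature method of Lyons-Victoir \cite{LV}, in the form that Feng-Zhang \cite{FZ} developed for stochastic Volterra integral equations. The difficulty in \cite{FZ} is that past noise keeps reentering the dynamics, so the state is not Markov. Their remedy, based on Viens-Zhang \cite{VZ}, is to replace the state by a function-valued process $\Theta$ that records the effect of the past noise on the future. The value function is a functional of $\Theta$. One expands it, matches the expectation of the expansion by a discrete measure on one period, bounds the remainder, and composes the periods by a telescoping sum.

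The program \eqref{BP} has the same difficulty. To make $X$ Markov one would have to store the bits that will be read again, and there may be $n$ of them. We order the variables by the time of their \emph{last} read and split the input as $(x,z)$, where $x$ consists of the first $i$ variables. Our auxiliary process $\Theta_i(x,\cdot)$ is the state of the machine when it has finished with $x$, regarded as a function of $z$. The value function is then a bounded linear functional of $\Theta_i$.

The new step is the estimate of the remainder under the cubature measure. In \cite{FZ} this follows from bounds on derivatives, which are not available here. We bound it instead in terms of the Gram kernel
\begin{equation}\label{gram0}
z\longmapsto\big\la\Theta_i(x,z),\Theta_i(x',z)\big\ra .
\end{equation}
This kernel is computed by a read-$(k-1)$ program of width $w^2$. So the cubature error for $k$ reads is controlled by the cubature error for $k-1$ reads, and we can argue by induction.

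The same kernel gives two more results. The first concerns non-oblivious programs, where the next position to be read may depend on the bits seen so far. For syntactic read-$k$ programs of size $s$ and any fixed integer $h\ge1$, Theorem \ref{thm-nonobl} gives
\begin{equation}\label{seed2}
\sigma\le(\log n)^{C_{k,h}}\Big(n^{1/h}\log(2s)+\log\frac1\eps\Big).
\end{equation}
For $k\ge2$ we know of no earlier generator with seed length $o(n)$ that covers all polynomial sizes. The second concerns an oblivious program that is given to us. Theorem \ref{thm-count} computes $\E[F(\xi)]$ within $\eps$ in deterministic time
\begin{equation}\label{time}
(nw/\eps)^{2^{O(k)}}.
\end{equation}
This is polynomial for fixed $k$, whereas enumerating the seeds of \cite{GV} takes time $\exp(\widetilde O(n^{1-1/2^{k-1}}))$.

We should point out which ingredients are already known. The generator is essentially the one of Forbes-Kelley \cite{FK}, and our contribution is its analysis. It belongs to the iterated restriction scheme of Ajtai-Wigderson \cite{AW}, as developed by Gopalan-Meka-Reingold-Trevisan-Vadhan \cite{GMRTV} and Haramaty-Lee-Viola \cite{HLV}; see also Chattopadhyay-Hatami-Hosseini-Lovett \cite{CHHL}. Our Taylor formula is the decomposition of \cite{FK}, written for an arbitrary function. Passing to a simpler class of tests by the Cauchy-Schwarz inequality is familiar from Babai-Nisan-Szegedy \cite{BNS}, and from the generators of Bogdanov-Viola \cite{BV}, Lovett \cite{Lovett}, and Viola \cite{Viola} for polynomials over finite fields.

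Here is the plan of the paper. In \S\ref{sect-Taylor} we define the auxiliary process, expand the value function, and estimate the remainder. In \S\ref{sect-one} we bound the cubature error over one period, and in \S\ref{sect-multi} we compose the periods and prove \eqref{seed1}. Non-oblivious programs are treated in \S\ref{sect-nonobl}, and the deterministic algorithm in \S\ref{sect-count}. Three routine proofs are collected in the Appendix.

\section{Taylor expansions on the cube}\label{sect-Taylor}

Throughout, $n\ge4$, logarithms are in base $2$, $\lambda:=\lceil\log n\rceil\ge2$, and $\xi$ is uniform on $\sg^n$ and independent of all other random variables. For a vector $y$ we write $y^S:=\prod_{j\in S}y_j$, $y_S:=(y_j)_{j\in S}$, and $y_{>i}:=(y_{i+1},\dots,y_n)$. A function of some of the variables is also regarded as a function of all $n$ of them. A \emph{restriction} of a function is obtained by fixing some variables to values in $\sg$.

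We identify $F:\sg^n\to\R$ with its multilinear extension $F(y)=\sum_{A\subset[n]}\widehat F(A)y^A$. A function defined by a formula on the cube, for example as a product, is always formed on the cube first and extended afterwards. Let $\Omega:=\{-1,0,1\}^n$. For $y,y'\in\Omega$ put $(y*y')_j:=y_j$ if $y_j\ne0$, and $(y*y')_j:=y'_j$ otherwise. This operation is associative, and
\begin{equation}\label{value}
F(y)=\E[F(y*\xi)],\quad y\in\Omega;\qquad\text{in particular}\quad F(0)=\E[F(\xi)].
\end{equation}
Thus the extension is the value function, and a zero coordinate stands for a coin that has not yet been tossed.

We denote by $\cB(k,w)$ the class of functions \eqref{BP} computed by read-$k$ programs of width $w$. We allow $L=0$, so $\cB(0,w)$ consists of the constants in $[-1,1]$. The class is closed under permutations of the variables. It is also closed under restrictions, since a step that reads a fixed variable can be merged into the preceding step or into the initial state.

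\subsection{The auxiliary process}

Our estimates use the following hypothesis on $F:\sg^n\to\R$, with integer parameters $0\le q\le n$ and $w\ge1$. The norm $|\cdot|$ is Euclidean.

\medskip
\noindent{\bf (H)} For each $i\in[q]$ there are maps $\Theta_i:\sg^i\times\sg^{n-i}\to\R^w$ and $U_i:\sg^{n-i}\to\R^w$ such that, for all $x\in\sg^i$ and $z\in\sg^{n-i}$,
\begin{equation}\label{split}
F(x,z)=\la\Theta_i(x,z),U_i(z)\ra,\qquad|\Theta_i(x,z)|\le1,\qquad|U_i(z)|\le\sqrt w.
\end{equation}

\noindent Given such maps, the \emph{derived functions} of $F$ are
\begin{equation}\label{derived}
\begin{aligned}
&\Gamma_i^{x,x'}(z):=\la\Theta_i(x,z),\Theta_i(x',z)\ra,&& i\in[q],\ x,x'\in\sg^i,\\
&\text{and the restrictions }F(x,\cdot),&& x\in\sg^q.
\end{aligned}
\end{equation}
Every function bounded by $1$ satisfies {\bf (H)} with $\Theta_i=F$ and $U_i=1$. The hypothesis is useful when the derived functions are simpler than $F$, as in the next lemma.

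\begin{lem}\label{lem-Theta}
Let $k\ge1$ and $F\in\cB(k,w)$. After a permutation of the variables, $F$ satisfies {\bf (H)} with $q=n$, and all its derived functions belong to $\cB(k-1,w^2)$.
\end{lem}

\begin{proof}
Let $T_i:=\max\{t:j_t=i\}$, with $T_i:=0$ if variable $i$ is never read. Number the variables so that $T_1\le\dots\le T_n$. Fix $i$ and write the input as $(x,z)$ with $x\in\sg^i$.

Let $\Theta_i(x,z)$ be the standard basis vector of $\R^w$ indexed by the state $X_{T_i}$. After time $T_i$ the program reads only variables of $z$. So we may define the $v$-th coordinate of $U_i(z)$ as the output of the program when it is started from state $v$ at time $T_i$. Then \eqref{split} holds.

Each variable of $z$ is either never read, or is read for the last time strictly after $T_i$. Hence it occurs at most $k-1$ times among $j_1,\dots,j_{T_i}$. Fix $x,x'$, and run the first $T_i$ steps on $(x,z)$ and on $(x',z)$ simultaneously, with the pair of states as the new state. At a step with $j_t>i$ both copies read the same bit of $z$, so one read serves both. A step with $j_t\le i$ is a fixed map of $[w]^2$, and we merge it into the preceding step or the initial state. Finally, $\Gamma_i^{x,x'}(z)$ is $1$ if the two states at time $T_i$ agree, and $0$ otherwise. Therefore $\Gamma_i^{x,x'}\in\cB(k-1,w^2)$. Since $q=n$, the restrictions in \eqref{derived} are constants.
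\end{proof}

\subsection{The Taylor expansion}

For $0\le i\le n$ and $S\subset[i]$, define
\begin{equation}\label{FS}
F^i_S(y_{>i}):=2^{-i}\sum_{x\in\sg^i}x^SF(x,y_{>i})=\sum_{A:\,A\cap[i]=S}\widehat F(A)\,y^{A\setminus S}.
\end{equation}
This is the mixed derivative of $F$ in the variables of $S$, taken at the point $(0,y_{>i})$. For an integer $r\ge1$, put
\[
\cS_i:=\{S\subset[i]:\ |S|=r,\ i\in S\}.
\]

\begin{prop}\label{prop-Taylor}
For any $F$, any $0\le q\le n$, and any $r\ge1$, we have $F=I_r+R_r$, where
\begin{equation}\label{Taylor}
I_r(y):=\sum_{S\subset[q],\,|S|<r}y^SF^q_S(y_{>q}),\qquad
R_r(y):=\sum_{i=1}^q\sum_{S\in\cS_i}y^SF^i_S(y_{>i}).
\end{equation}
\end{prop}

\begin{proof}
By \eqref{FS}, $I_r$ is the sum of the monomials $\widehat F(A)y^A$ with $|A\cap[q]|<r$. For every other $A$ there is exactly one $i\in[q]$ with $A\cap[i]\in\cS_i$, namely the $r$-th smallest element of $A$.
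\end{proof}

When $q=n$, $I_r$ is the Taylor polynomial of $F$ at $0$ of degree $r-1$. The case $q<n$ is needed only in \S\ref{sect-nonobl}.

\subsection{The remainder estimate}

Let $W$ be the canonical random vector on $\Omega$, and let $\E^Q$ denote expectation when $W$ has law $Q$. Under {\bf (H)}, for $i\in[q]$ and $S,S'\subset[i]$, we set
\begin{equation}\label{GSS}
\Gamma^i_{S,S'}:=4^{-i}\sum_{x,x'\in\sg^i}x^S(x')^{S'}\,\Gamma_i^{x,x'}.
\end{equation}
The next estimate removes $U_i$ from the remainder and leaves only the Gram kernels.

\begin{thm}\label{thm-remainder}
Let {\bf (H)} hold. Then $\sum_{S\in\cS_i}\Gamma^i_{S,S}(0)\le1$ for each $i\in[q]$. Moreover, for every probability measure $Q$ on $\Omega$,
\begin{equation}\label{Rest}
\big|\E^Q[R_r(W)]\big|\le\sqrt w\,\sum_{i=1}^q\Big(\sum_{S,S'\in\cS_i}\E^Q\big[W^SW^{S'}\,\Gamma^i_{S,S'}(W_{>i})\big]\Big)^{1/2}.
\end{equation}
\end{thm}

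\begin{proof}
Fix $i$. For $z\in\sg^{n-i}$ let $c_S(z):=2^{-i}\sum_xx^S\Theta_i(x,z)\in\R^w$. On the cube we have
\[
F^i_S(z)=\la c_S(z),U_i(z)\ra,\qquad\Gamma^i_{S,S'}(z)=\la c_S(z),c_{S'}(z)\ra .
\]
Parseval's identity gives $\sum_{S\subset[i]}|c_S(z)|^2=2^{-i}\sum_x|\Theta_i(x,z)|^2\le1$. Averaging over $z$ proves the first claim.

Let $\zeta:=(W*\xi)_{>i}\in\sg^{n-i}$. By \eqref{value}, every function $f$ on $\sg^{n-i}$ satisfies
\begin{equation}\label{fill}
\E^Q[f(\zeta)\mid W]=f(W_{>i}).
\end{equation}
Apply this to $f=F^i_S$, and then use the Cauchy-Schwarz inequality:
\begin{align*}
\Big|\E^Q\Big[\sum_{S\in\cS_i}W^SF^i_S(W_{>i})\Big]\Big|^2
&=\Big|\E^Q\Big[\Big\la\sum_{S\in\cS_i}W^Sc_S(\zeta),\,U_i(\zeta)\Big\ra\Big]\Big|^2\\
&\le w\,\E^Q\Big[\Big|\sum_{S\in\cS_i}W^Sc_S(\zeta)\Big|^2\Big]
=w\sum_{S,S'\in\cS_i}\E^Q\big[W^SW^{S'}\Gamma^i_{S,S'}(\zeta)\big].
\end{align*}
By \eqref{fill} with $f=\Gamma^i_{S,S'}$, we may replace $\zeta$ by $W_{>i}$ in the last expression. Taking square roots and summing over $i$ gives \eqref{Rest}.
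\end{proof}

\begin{rem}
(i) For a read-once program, $\Theta_i$ does not depend on $z$. The $\Gamma^i_{S,S'}$ are then constants, and the right side of \eqref{Rest} involves only moments of $W$ of order $2r$. This is the argument of \cite{FK}.

(ii) For $k\ge2$, the map $\Theta_i$ may still read the variables of $x$ a full $k$ times. This does no harm, because those variables are averaged out in \eqref{GSS}. Each term of \eqref{Rest} depends on at most $2r$ of the coordinates $W_1,\dots,W_i$, and we shall condition on them.
\end{rem}

\section{Cubature measures: one period}\label{sect-one}

\subsection{The cubature measure}

Fix an integer $1\le a\le\lambda$ and set
\begin{equation}\label{delta}
\delta:=2^{-a},\qquad\Lambda:=\frac{20\lambda}{a}\ge20.
\end{equation}
The choice $a=1$ suffices for \eqref{seed1} and \eqref{seed2}. In one period each coin is tossed with probability $\delta$. That is, under the reference measure $\PP$ on $\Omega$ the $W_j$ are independent, with $\PP(W_j=0)=1-\delta$ and $\PP(W_j=\pm1)=\delta/2$. Then
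\begin{equation}\label{moments}
\E^\PP[F(W)]=F(0),\qquad\E^\PP[W^SW^{S'}]=\delta^{|S|}\,\mathbf 1_{\{S=S'\}}.
\end{equation}

\begin{defn}\label{def-cub}
Let $N\ge0$ be an integer. A probability measure $Q$ on $\Omega$ is an \emph{$N$-cubature measure} if $W_S$ has the same law under $Q$ and $\PP$ whenever $|S|\le N$. We set
\[
\err_N(F):=\sup\big\{|\E^Q[F(W)]-F(0)|:\ Q\text{ is an $N$-cubature measure}\big\}.
\]
For a class $\cC$ and a real number $\ell>0$, we denote by $N^*(\cC,\ell)$ the least $N$ such that $\err_N(F)\le2^{-\ell}$ for all $F\in\cC$.
\end{defn}

The map $\err_N$ is a seminorm. It is nonincreasing in $N$ and invariant under permutations of the variables. It vanishes on functions of at most $N$ variables, so $N^*(\cC,\ell)\le n$ is well defined. Clearly $N^*(\cC,\ell)$ is nondecreasing in $\ell$.

Conditioning on a few coordinates costs only as many orders of accuracy. The proof is in the Appendix.

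\begin{lem}\label{lem-cond}
Let $S\subset[n]$ and let $Q$ be an $(N+|S|)$-cubature measure. Let $\varphi:\{-1,0,1\}^S\to[-1,1]$ be arbitrary, and let $f:\sg^n\to\R$ not depend on the variables in $S$. Then
\[
\big|\E^Q[\varphi(W_S)f(W)]-\E^\PP[\varphi(W_S)]\,f(0)\big|\le\err_N(f).
\]
\end{lem}

\subsection{The error estimate}

\begin{prop}\label{prop-step}
Let $F$ satisfy {\bf (H)}, and assume that $\err_N(f)\le\eta$ for all its derived functions $f$. Then, for every $r\ge1$,
\begin{equation}\label{step}
\err_{N+2r}(F)\le n^r\eta+n\sqrt w\,\big(\delta^r+n^{2r}\eta\big)^{1/2}.
\end{equation}
\end{prop}

\begin{proof}
Let $Q$ be an $(N+2r)$-cubature measure. By \eqref{FS} and \eqref{GSS}, the functions $F^q_S$ and $\Gamma^i_{S,S'}$ are averages of derived functions taken with signs. Hence $\err_N$ is at most $\eta$ on each of them.

Consider first $I_r$. By Lemma \ref{lem-cond}, $\E^Q[W^SF^q_S(W_{>q})]$ is within $\eta$ of $\E^\PP[W^S]F^q_S(0)$. The latter equals $F(0)$ if $S=\emptyset$, and $0$ otherwise. There are at most $n^r$ sets $S$ with $|S|<r$, so
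\[
|\E^Q[I_r(W)]-F(0)|\le n^r\eta.
\]

Now let $S,S'\in\cS_i$. The set $S\cup S'\subset[i]$ has at most $2r$ elements, and $\Gamma^i_{S,S'}$ does not depend on these variables. Apply Lemma \ref{lem-cond} with $\varphi(W_{S\cup S'})=W^SW^{S'}$. By \eqref{moments},
\[
\E^Q\big[W^SW^{S'}\Gamma^i_{S,S'}(W_{>i})\big]\le\delta^r\,\mathbf 1_{\{S=S'\}}\,\Gamma^i_{S,S}(0)+\eta.
\]
There are at most $n^{2r}$ such pairs. Theorem \ref{thm-remainder} then gives $|\E^Q[R_r(W)]|\le n\sqrt w(\delta^r+n^{2r}\eta)^{1/2}$, and Proposition \ref{prop-Taylor} completes the proof.
\end{proof}

\begin{cor}\label{cor-step}
Let $\ell\ge\lambda$. Assume that every $F\in\cC$ satisfies {\bf (H)}, after a permutation of the variables, with $w\le2^\ell$ and with all derived functions in $\cC'$. Then
\begin{equation}\label{recursion}
N^*(\cC,\ell)\le14\ell+N^*(\cC',\Lambda\ell).
\end{equation}
\end{cor}

\begin{proof}
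In \eqref{step} take $N:=N^*(\cC',\Lambda\ell)$, $\eta:=2^{-\Lambda\ell}$, and $r:=\lceil6\ell/a\rceil$. Since $a\le\lambda\le\ell$, we have $r\le7\ell/a$, and so $2r\le14\ell$. Moreover,
\[
\delta^r\le2^{-6\ell},\qquad n^r\eta\le n^{2r}\eta\le2^{(14-20)\lambda\ell/a}\le2^{-6\ell},\qquad n\sqrt w\le2^{3\ell/2}.
\]
Thus $\err_{N+2r}(F)\le2^{-6\ell}+2^{(1-3\ell)/2}$. This is at most $2^{-\ell}$, because $\ell\ge2$.
\end{proof}

We can now bound the order of the cubature measure that one period requires.

\begin{thm}\label{thm-one}
For all $k,w\ge1$ and $\ell\ge\max(\lambda,\log w)$,
\[
N^*(\cB(k,w),\ell)\le15\,\Lambda^{k-1}\ell.
\]
\end{thm}

\begin{proof}
Lemma \ref{lem-Theta} and Corollary \ref{cor-step} give
\[
N^*(\cB(k,w),\ell)\le14\ell+N^*(\cB(k-1,w^2),\Lambda\ell).
\]
Since $\Lambda\ell\ge\max(\lambda,\log w^2)$, this can be iterated. After $k$ steps we reach a class of constants, for which $N^*=0$. It remains to note that $14(1+\Lambda+\dots+\Lambda^{k-1})\le15\Lambda^{k-1}$ for $\Lambda\ge20$.
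\end{proof}

\section{Cubature measures: multiple periods}\label{sect-multi}

\subsection{Composition of the periods}

One period assigns only a fraction $\delta$ of the variables. Set $M:=2\lambda/\delta$, and let $W^1,\dots,W^M,Y$ be independent. Each $W^m$ is distributed according to an $N$-cubature measure. The vector $Y\in\sg^n$ is such that $Y_S$ is uniform whenever $|S|\le N$. Define
\begin{equation}\label{Z}
Z:=W^1*\dots*W^M*Y\in\sg^n.
\end{equation}
The following telescoping argument is common to \cite{LV,FZ} and \cite{AW,FK}.

\begin{prop}\label{prop-multi}
Let $\cC$ be a class of $[-1,1]$-valued functions that is closed under restrictions, and let $N\ge\max(\ell,N^*(\cC,\ell))$. Then
\[
|\E[F(Z)]-F(0)|\le4n^2\,2^{-\ell}\qquad\text{for all }F\in\cC.
\]
Moreover, such a $Z$ can be generated explicitly from $(M+1)(\lambda+1)N\le C2^a\lambda^2N$ random bits, where $C$ is an absolute constant.
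\end{prop}

\begin{proof}
Put $Z^0:=0$ and $Z^m:=Z^{m-1}*W^m$. For $y\in\Omega$, the restriction $F_y(x):=F(y*x)$ belongs to $\cC$. Its multilinear extension satisfies $F_y(y')=F(y*y')$ for $y'\in\Omega$, and in particular $F_y(0)=F(y)$. Conditioning on $Z^{m-1}=y$, we obtain
\[
|\E[F(Z^m)]-\E[F(Z^{m-1})]|\le\max_{y\in\Omega}\err_N(F_y)\le2^{-\ell},\qquad m=1,\dots,M.
\]
If $Z^M$ has fewer than $N$ zeros, then $Y$ is uniform on them, and $\E[F(Z)\mid Z^M]=F(Z^M)$ by \eqref{value}. A given set of $N$ coordinates of $Z^M$ vanishes with probability $(1-\delta)^{MN}\le e^{-2\lambda N}$. So $Z^M$ has at least $N$ zeros with probability at most $(ne^{-2\lambda})^N\le2^{-N}\le2^{-\ell}$. Altogether the error is at most $(M+2)2^{-\ell}$. Since $2^a<2n$ and $\lambda\le n-1$, we have $M+2\le4n^2$.

For the construction, fix distinct elements $\alpha_1,\dots,\alpha_n$ of the field with $2^{\lambda+1}$ elements. A uniformly random polynomial $p$ of degree less than $N$ over this field costs $(\lambda+1)N$ bits. For $|S|\le N$, the values $p(\alpha_j)$, $j\in S$, are independent uniform strings of $\lambda+1$ bits. Set $W_j:=0$ unless the first $a$ bits of $p(\alpha_j)$ all vanish, and in that case let the last bit determine $W_j\in\sg$. This defines an $N$-cubature measure. We use $M$ independent polynomials for $W^1,\dots,W^M$, and the last bits of the values of one more for $Y$. The field has fewer than $4n$ elements, so it can be constructed in time polynomial in $n$.
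\end{proof}

\subsection{The generator for oblivious programs}

The main result of the paper now follows.

\begin{thm}\label{thm-main}
Let $k,w\ge1$, $\eps\in(0,1)$, and let $1\le a\le\lambda$ be an integer. There is an explicit pseudorandom generator with error $\eps$ for the class of all oblivious read-$k$ branching programs of width $w$ on $n$ variables, with seed length at most
\[
C\,2^a\Big(\frac{20\lambda}{a}\Big)^{k-1}\lambda^2\log\frac{nw}{\eps},
\]
where $C$ is an absolute constant. In particular, $a=1$ gives \eqref{seed1}.
\end{thm}

\begin{proof}
Take $\ell:=\lceil\log(4n^2w/\eps)\rceil$ and $N:=\lceil15\Lambda^{k-1}\ell\rceil$, and combine Theorem \ref{thm-one} with Proposition \ref{prop-multi}.
\end{proof}

We record two consequences, which are proved in the Appendix. A \emph{read-$k$ formula} is a binary tree with arbitrary binary Boolean gates at the inner nodes and variables at the leaves, in which each variable labels at most $k$ leaves.

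\begin{cor}\label{cor-appl}
(i) Every read-$k$ formula computes a function in $\cB(k,2kn)$. Hence, for fixed $k$, these formulas have an explicit generator with error $\eps$ and seed length $O(\log^{k+1}n\log(n/\eps))$.

(ii) Given any reading sequence $j_1,\dots,j_L$, one can construct an explicit generator with error $\eps$ for the programs \eqref{BP} of width $w$ with this sequence, with seed length
\[
O\Big(\frac{L}{\log n}+\sqrt n\,\log^2n\,\log\frac{nw}{\eps}\Big).
\]
\end{cor}

For linear length, polynomial width, and inverse polynomial error, (ii) gives $O(n/\log n)$. The bound of \cite{GV} in the same setting is $O(n/\log\log n)$.

\section{The non-oblivious model}\label{sect-nonobl}

A general \emph{branching program} is a finite directed acyclic graph with a start node and two sinks, $0$ and $1$. Each inner node is labelled by a variable and has two outgoing edges, marked $-1$ and $1$. An input determines a path from the start node to a sink, and this sink is the output. The \emph{size} is the number of inner nodes. The program is (syntactic) \emph{read-$k$} if each variable labels at most $k$ nodes on every directed path. This is the deterministic case of the model of \cite{BRS}.

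Let $\cR(k,s,\nu)$ be the class of functions computed by read-$k$ programs of size at most $s$ in which at most $\nu$ distinct variables occur. It is closed under permutations, and also under restrictions, since a node with a fixed variable can be bypassed. A product of such functions is computed by identifying the sink $1$ of each program with the start node of the next. The sizes add, and for each variable so do the bounds on the number of its occurrences along a path.

Lemma \ref{lem-Theta} fails here, because the two runs in \eqref{gram0} need not read $z$ in the same order. We shall force them to agree on a coarse scale. The variables on which this is not enough will form a small set, which we treat at the next scale.

\subsection{Reduction to fewer variables}

Fix positive integers $k,s,b$. For $0\le d\le k$, let $\cP_d$ be the class of products $F=g_1\cdots g_J$, with $0\le J\le2kn$, for which there are sets $A_1,\dots,A_J,E\subset[n]$ such that:

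\medskip
\noindent{\bf (P1)} $|A_j|\le b$, and $g_j$ is computed by a read-$(2^{k-d}k)$ program of size at most $2^{k-d}s$ with labels in $A_j$;

\noindent{\bf (P2)} every variable belongs to at most $k$ of the sets $A_j$;

\noindent{\bf (P3)} $|E|\le(k-d)b$, and every variable outside $E$ belongs to at most $d$ of the sets $A_j$.

\medskip
The next lemma is a version of the decomposition by traces in \cite{BRS,Ok}. We need the terms to have disjoint supports and the factors to be programs, so we include a proof in the Appendix.

\begin{lem}\label{lem-trace}
Every $F\in\cR(k,s,\nu)$ is a sum of at most $(3s)^{k\nu/b}$ functions from $\cP_k$.
\end{lem}

\begin{prop}\label{prop-scale}
Let $\cR':=\cR(2^kk^2,\,2^{k+1}kns,\,kb)$. For every $\ell\ge\lambda$,
\[
N^*(\cP_k,\ell)\le\Lambda^k\ell+N^*(\cR',\Lambda^k\ell).
\]
\end{prop}

\begin{proof}
Let $F\in\cP_d$. By {\bf (P1)} and {\bf (P2)}, $F$ has a read-$(2^kk^2)$ program of size at most $2kn\cdot2^ks$. Since $|E|\le kb$, fixing all the variables outside $E$ gives a function in $\cR'$. If $d=0$, then $F$ does not involve those variables at all, so $\cP_0\subset\cR'$.

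Now let $d\ge1$. We verify {\bf (H)} with $w=1$ and $q:=n-|E|$. Put $T_i:=\max\{j:i\in A_j\}$, with $T_i:=0$ if there is no such $j$. Number the variables so that $E=\{q+1,\dots,n\}$ and $T_1\le\dots\le T_q$. For $i\in[q]$ define
\[
\Theta_i:=\prod_{j\le T_i}g_j,\qquad U_i:=\prod_{j>T_i}g_j.
\]
No set $A_j$ with $j>T_i$ meets $[i]$, so \eqref{split} holds. We have already seen that the restrictions in \eqref{derived} belong to $\cR'$.

We claim that $\Gamma_i^{x,x'}\in\cP_{d-1}$. If $T_i=0$, it is the empty product. Otherwise
\[
\Gamma_i^{x,x'}(z)=\prod_{j\le T_i}\big[g_j(x,z)\,g_j(x',z)\big],
\]
and we take the sets $A'_j:=A_j\setminus[i]$ for $j\le T_i$, together with $E':=E\cup A_{T_i}$. Each bracket has a program with at most twice the size and twice the number of reads allowed for $g_j$. This gives {\bf (P1)} with $d-1$ in place of $d$. Condition {\bf (P2)} is inherited, and $|E'|\le(k-d+1)b$. Let $i'\notin E'$. If $i'\le i$, it belongs to no $A'_j$. If $i'>i$, then $i'\le q$, so $T_{i'}\ge T_i$. Equality is impossible because $i'\notin A_{T_i}$. Hence one of the at most $d$ sets $A_j$ containing $i'$ has index larger than $T_i$, and $i'$ belongs to at most $d-1$ of the $A'_j$. This proves {\bf (P3)} and the claim.

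Write $N_d(\ell):=N^*(\cP_d\cup\cR',\ell)$. By Corollary \ref{cor-step}, and since $N^*(\cR',\ell)\le N_{d-1}(\Lambda\ell)$,
\[
N_d(\ell)\le14\ell+N_{d-1}(\Lambda\ell),\qquad N_0(\ell)=N^*(\cR',\ell).
\]
Therefore $N_k(\ell)\le15\Lambda^{k-1}\ell+N^*(\cR',\Lambda^k\ell)$, which implies the result.
\end{proof}

\subsection{The generator for non-oblivious programs}

\begin{thm}\label{thm-nonobl}
For all integers $k,h\ge1$ there is a constant $C_{k,h}$ with the following property. For all $s\ge1$ and $\eps\in(0,1)$, there is an explicit pseudorandom generator with error $\eps$ for syntactic read-$k$ branching programs of size $s$ on $n$ variables, with seed length at most
\[
(\log n)^{C_{k,h}}\Big(n^{1/h}\log(2s)+\log\frac1\eps\Big).
\]
\end{thm}

\begin{proof}
Take $a=1$, so that $\Lambda=20\lambda$, and let $\mu:=\lceil n^{1/h}\rceil$. Start from $k_0:=k$, $s_0:=s$, $\nu_0:=n$, and $\ell_0:=\lceil\log(4n^2/\eps)\rceil$. For $0\le t<h$ put $b_t:=\lceil\nu_t/\mu\rceil$ and
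\begin{equation}\label{param}
\begin{gathered}
k_{t+1}:=2^{k_t}k_t^2,\qquad s_{t+1}:=2^{k_t+1}k_tns_t,\qquad\nu_{t+1}:=k_tb_t,\\
\ell'_t:=\ell_t+k_t\mu\lceil\log(3s_t)\rceil,\qquad\ell_{t+1}:=\Lambda^{k_t}\ell'_t.
\end{gathered}
\end{equation}
Write $\cR_t:=\cR(k_t,s_t,\nu_t)$, and apply the previous subsection with $(k,s,b)=(k_t,s_t,b_t)$. By Lemma \ref{lem-trace}, a function in $\cR_t$ is a sum of at most $(3s_t)^{k_t\mu}\le2^{\ell'_t-\ell_t}$ functions from $\cP_{k_t}$. Since $\err_N$ is a seminorm, Proposition \ref{prop-scale} yields
\[
N^*(\cR_t,\ell_t)\le N^*(\cP_{k_t},\ell'_t)\le\ell_{t+1}+N^*(\cR_{t+1},\ell_{t+1}).
\]
A function in $\cR_h$ depends on at most $\nu_h$ variables, so $N^*(\cR_h,\ell_h)\le\nu_h$. Hence
\[
N^*(\cR_0,\ell_0)\le N:=\ell_1+\dots+\ell_h+\nu_h.
\]

It remains to bound $N$. Let $C$ denote constants that depend only on $k$ and $h$. For $t\le h$, induction on \eqref{param} gives
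\[
k_t\le C,\qquad s_t\le Cn^ts,\qquad\nu_t\le Cn^{1-t/h},\qquad\ell_t\le\lambda^C\big(\ell_0+\mu\log(2s)\big).
\]
For the last bound, note that $\mu$ enters the recursion for $\ell_t$ only through an additive term. In particular $\nu_h\le C$, and $\ell_0\le N\le\lambda^C(n^{1/h}\log(2s)+\log(1/\eps))$. The theorem follows from Proposition \ref{prop-multi}.
\end{proof}

\section{Deterministic approximate counting}\label{sect-count}

\subsection{The algorithm}

Enumerating the seeds in Theorem \ref{thm-main} takes quasi-polynomial time. When the program is given, we can adapt the nodes to it and keep their number fixed from one step to the next. This plays the role of the recombination of Litterer-Lyons \cite{LL}. The selection rule is the classical greedy balancing of vectors, see Alon-Spencer \cite{AS}. The vectors lie in a space of exponential dimension, but Lemma \ref{lem-Theta} lets us approximate their inner products recursively.

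\begin{thm}\label{thm-count}
There is a deterministic algorithm which, given an oblivious read-$k$ program \eqref{BP} of width $w$ and $\eps\in(0,1)$, runs in time $(nw/\eps)^{2^{O(k)}}$ and outputs $K:=\lceil2wn^2/\eps^2\rceil$ points $x^1,\dots,x^K\in\sg^n$ such that
\[
\Big|\frac1K\sum_{p=1}^KF(x^p)-\E[F(\xi)]\Big|\le\eps.
\]
The points do not depend on $G$.
\end{thm}

\begin{proof}
We use induction on $k$. For $k=0$ any points will do. Let $k\ge1$, and order the variables as in Lemma \ref{lem-Theta}. For $x\in\sg^i$ put $u_i(x):=F(x,0)$, so that $u_0=\E[F(\xi)]$ and $u_n=F$. We choose the $i$-th coordinates of all the points at step $i$.

Assume that the prefixes $y^1,\dots,y^K\in\sg^{i-1}$ have been chosen. Let $\cH:=L^2(\sg^{n-i};\R^w)$, with the uniform measure, and define
\[
D_p:=\tfrac12\big[\Theta_i((y^p,1),\cdot)-\Theta_i((y^p,-1),\cdot)\big]\in\cH.
\]
Then $\|D_p\|_\cH\le1$ and $\|U_i\|_\cH\le\sqrt w$. By \eqref{split} and \eqref{derived}, for $\theta\in\sg$,
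\begin{gather}
u_i(y^p,\theta)-u_{i-1}(y^p)=\theta\,\la D_p,U_i\ra_\cH,\label{incr}\\
\la D_p,D_{p'}\ra_\cH=\frac14\sum_{\theta,\theta'\in\sg}\theta\theta'\;\Gamma_i^{(y^p,\theta),(y^{p'},\theta')}(0).\label{gram}
\end{gather}
The proof of Lemma \ref{lem-Theta} constructs read-$(k-1)$ programs of width $w^2$ for the four kernels in \eqref{gram}. We call the algorithm on each of them with accuracy $1/K$, and obtain rational numbers $\gamma_{pp'}$ with $|\gamma_{pp'}-\la D_p,D_{p'}\ra_\cH|\le1/K$. For $p=1,\dots,K$ in turn, choose $\theta_p\in\sg$ so that
\[
\theta_p\sum_{p'<p}\theta_{p'}\gamma_{pp'}\le0,
\]
and append $\theta_p$ to $y^p$. Then
\[
\Big\|\sum_{p=1}^K\theta_pD_p\Big\|_\cH^2\le K+2\sum_{p'<p}\Big(\theta_p\theta_{p'}\gamma_{pp'}+\frac1K\Big)\le2K.
\]
By \eqref{incr}, step $i$ changes the average of the value function over the $K$ prefixes by at most $\sqrt{2w/K}\le\eps/n$. Summing over $i$ gives the error bound.

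For the running time, put $\beta:=nw/\eps\ge4$, so that $K\le3\beta^2$. There are at most $2nK^2\le\beta^8$ recursive calls, and the corresponding parameter of each is $nw^2K\le\beta^5$. The kernels take values in $\{0,1\}$, so their empirical averages are computed exactly by counting. The time therefore satisfies
\[
\tau_k(\beta)\le\beta^8\big[\tau_{k-1}(\beta^5)+(k\beta)^{O(1)}\big],\qquad\tau_0(\beta)\le\beta^{O(1)}.
\]
This gives $\tau_k(\beta)\le\beta^{O(5^k)}$.
\end{proof}

By Corollary \ref{cor-appl} (i), for fixed $k$ the fraction of satisfying assignments of a read-$k$ formula can thus be computed, within additive error $\eps$, in deterministic time polynomial in $n/\eps$.

\subsection{Concluding remarks}

We do not claim that \eqref{seed1} is optimal. Each additional read costs a factor of order $\log n$, because the gain $\delta^r$ in \eqref{step} competes with the number $n^{2r}$ of pairs $(S,S')$. We do not know whether the exponent of $\log n$ can be made independent of $k$. Taking $a$ proportional to $\lambda$ reduces the cost per read to a constant factor, at the price of a power of $n$. This is why Theorem \ref{thm-main} remains nontrivial for $k$ up to a small multiple of $\log n$.

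For non-oblivious programs we do not reach a polylogarithmic seed, since the number of reads $k_t$ in \eqref{param} is exponentiated at each scale. Lemma \ref{lem-trace} also uses the syntactic restriction, so our results do not cover programs in which only the paths followed by actual inputs are required to be read-$k$.

\section{Appendix}

\noindent{\bf Proof of Lemma \ref{lem-cond}.}
Fix $y\in\{-1,0,1\}^S$, and note that $Q(W_S=y)=\PP(W_S=y)>0$. Let $Q_y$ be the product of the $\PP$-law of $W_S$ and the conditional $Q$-law of $W_{[n]\setminus S}$ given $W_S=y$. If $A\subset[n]\setminus S$ and $|A|\le N$, then $(W_S,W_A)$ has the same law under $Q$ and $\PP$. So the conditional $Q$-law of $W_A$ is its $\PP$-law. It follows that $Q_y$ is an $N$-cubature measure. Since $f$ does not depend on the variables in $S$,
\[
\big|\E^Q[f(W)\mid W_S=y]-f(0)\big|=\big|\E^{Q_y}[f(W)]-f(0)\big|\le\err_N(f).
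\]
Multiply the difference by $\varphi(y)\PP(W_S=y)$ and sum over $y$. \qed

\bigskip
\noindent{\bf Proof of Corollary \ref{cor-appl}.}
(i) We show by induction that a formula with $t$ leaves has an oblivious program of width $2t$ that makes one read per leaf. This is clear for $t=1$. Otherwise, let the two subformulas at the root have $t_1\ge t_2$ leaves. Evaluate the larger one first, in width $2t_1\le2t$. Then keep its value while evaluating the smaller one, in width $2\cdot2t_2\le2t$. The final state determines the output. Since $t\le kn$, the claim follows, and Theorem \ref{thm-main} gives the generator.

(ii) Let $k:=\lceil\lambda/26\rceil$ and $a:=\lceil\lambda/4\rceil$. At most $L/k\le26L/\lambda$ variables are read more than $k$ times, and we assign independent uniform bits to them. Conditionally on these bits, the function belongs to $\cB(k,w)$. For the other variables we use the generator of Theorem \ref{thm-main} with an independent seed. Since $20\lambda/a\le80$ and $80^{1/26}\le2^{1/4}$, we have $2^a(20\lambda/a)^{k-1}\le2\cdot2^{\lambda/2}=O(\sqrt n)$. \qed

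\bigskip
\noindent{\bf Proof of Lemma \ref{lem-trace}.}
We consider only nodes that can be reached from the start node $v_0$. For such a node $v$ and a variable $i$, let $c_v(i)\in\{0,\dots,k\}$ be the largest number of nodes labelled $i$ on a path from $v_0$ to $v$, not counting $v$ itself. Concatenating paths shows that, for any path from $u$ to $v$,
\begin{equation}\label{mono}
c_v(i)\ge c_u(i),\quad\text{with strict inequality if $i$ labels a node of the path other than $v$.}
\end{equation}
Let $|c_v|:=\sum_ic_v(i)\le k\min(\nu,n)$, and call $\lfloor|c_v|/b\rfloor$ the \emph{level} of $v$. Levels do not decrease along a path.

The \emph{trace} of an accepted input is the list of those edges of its path along which the level increases. A trace has at most $k\min(\nu,n)/b$ edges, and the program has at most $2s$ edges. So there are at most $(2s+1)^{k\nu/b}\le(3s)^{k\nu/b}$ traces. The function $F$ is the sum, over the traces that occur, of the indicator that the input is accepted with that trace. We show that each such indicator belongs to $\cP_k$.

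Fix a trace with edges $u_1\to v_1,\dots,u_{J-1}\to v_{J-1}$, and let $u_J=v_J$ be the sink $1$. Then $J\le kn+1\le2kn$, and the nodes $v_{j-1}$ and $u_j$ have the same level for each $j\in[J]$. Let $g_j(x):=1$ if the computation on $x$ started at $v_{j-1}$ reaches $u_j$ and, when $j<J$, leaves $u_j$ by the $j$-th edge of the trace. Let $g_j(x):=0$ otherwise. The level is constant along every path from $v_{j-1}$ to $u_j$, so $g_1\cdots g_J$ is the required indicator.

Let $A_j$ be the set of labels of the inner nodes that lie on a path from $v_{j-1}$ to $u_j$, endpoints included. Keep only these nodes, and redirect each edge that leaves them to the appropriate sink. This gives a read-$k$ program for $g_j$ of size at most $s$ with labels in $A_j$. By \eqref{mono}, every $i\in A_j$, except possibly the label of $u_j$, satisfies $c_{u_j}(i)>c_{v_{j-1}}(i)$. Since the two nodes have the same level,
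\[
|A_j|\le|c_{u_j}|-|c_{v_{j-1}}|+1\le b.
\]
This proves {\bf (P1)} with $d=k$. Again by \eqref{mono}, the sequence $c_{v_0}(i),\dots,c_{v_J}(i)$ is nondecreasing, and it increases at every $j$ with $i\in A_j$. Its values lie in $\{0,\dots,k\}$, so $i$ belongs to at most $k$ of the sets $A_j$. This proves {\bf (P2)}, and {\bf (P3)} with $E=\emptyset$. \qed

\end{document}
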